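# Co-adapted coupling of iterated Brownian integrals: Kendall's conjecture holds only in dimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** W. S. Kendall conjectured in 2007 that Brownian motion can be coupled co-adaptedly and successfully together with any finite set of its iterated path and time integrals. We prove the conjecture in dimension one and disprove it in every dimension $d\ge2$. For $d\ge3$ it fails even without time integrals: Brownian motion on the free step-$N$ Carnot group has successful co-adapted couplings if and only if $N\le2$. We also obtain a uniformly ergodic hypoelliptic diffusion on a compact manifold whose co-adapted copies never meet. The method adapts the invariant errors and cost functions that Lageman, Trumpf and Mahony used to design observers on Lie groups.

## 1. The problem and the results

A coupling of two solutions of a stochastic differential equation is *co-adapted* if their driving processes $B,\tilde B$ are Brownian motions in one common filtration. Such couplings are also called immersion couplings, and they include the Markovian couplings. A coupling is *successful* if the solutions meet in finite time almost surely.

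Give the letter $e_0$ weight 2 and the letters $e_1,\dots,e_d$ weight 1. Let $G_{d,N}$ be the simply connected group whose Lie algebra is free on these letters modulo terms of weight greater than $N$. The solution of
$$dX=X\circ\Big(e_0\,dt+\sum_{i=1}^d e_i\,dB^i\Big)\tag{1}$$
records all iterated path and time integrals of weight at most $N$. Membership of the group encodes the algebraic relations between these integrals. Two starting points are *compatible* if they have the same time coordinate.

**Conjecture (Kendall [3]).** For all $d$ and $N$, the diffusion (1) has a successful co-adapted coupling from any two compatible starting points.

### Previous results

Successful co-adapted couplings have been given for Brownian motion together with:

- one Lévy area, or one time integral (Ben Arous, Cranston and Kendall [1]);
- finitely many linear time integrals $\int\cdots\int B\,ds\cdots dt$ (Kendall and Price [2]);
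- all Lévy areas, in every dimension (Kendall [3]; the general question is restated as open in [4]);
- Stratonovich integrals of polynomial one-forms in the plane, without time integrals (Banerjee and Kendall [5]).

Bénéfice [6] treats $SU(2)$. Banerjee and Kendall [5] leave open both nonzero drift and higher dimensions.

The negative results known for such diffusions are quantitative. Co-adapted couplings can miss the optimal total variation rate [7, 8, 9], and cannot in general keep two Heisenberg Brownian motions at bounded distance [10]. I know of no earlier counterexample to the conjecture.

### New results

**Theorem 1.** The conjecture is true for $d=1$ and every $N$. The coupling time can be chosen to have a finite moment of some positive order.

**Theorem 2.** Let $B$ be a complex Brownian motion, and consider the diffusion $(B,A_1,A_2)$ in $\mathbb C^3$ with
$$dA_1=B\,dt,\qquad dA_2=B^2\,dt.$$
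Under every co-adapted coupling, two copies started at distinct points almost surely never meet.

This diffusion is a function of (1) whenever $d\ge2$ and $N\ge4$. Hence **the conjecture is true if and only if $d=1$.** Theorem 2 covers every pair of distinct starting points, so a stricter notion of compatibility cannot rescue the conjecture.

**Theorem 3.** There is an 11-dimensional Carnot group of rank 3 and step 3 on which two co-adapted Brownian motions started at distinct points almost surely never meet. Consequently, for $d\ge3$, Brownian motion on the free Carnot group of rank $d$ and step $N$ has successful co-adapted couplings from all pairs of points if and only if $N\le2$.

The "if" direction is Kendall's theorem [3], which is therefore sharp.

**Corollary 4.** There is a hypoelliptic diffusion on a compact connected manifold that converges to equilibrium exponentially fast in total variation, uniformly in the starting point, although co-adapted copies started at distinct points almost surely never meet.

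The obstruction in Theorems 2 and 3 also comes only from co-adaptedness. After Brownian rescaling, the time-$t$ law from any starting point is the image of the time-1 law from the origin under an affine map tending to the identity. The latter law has a density by Hörmander's theorem. So the laws from any two starting points merge in total variation.

We do not decide the variant with $d=2$, arbitrary step and no time integrals.

### Method

Lageman, Trumpf and Mahony [11, §§3, 5] compare two trajectories of a left-invariant system through the errors
$$E_r=\tilde XX^{-1},\qquad E_l=X^{-1}\tilde X.$$
Under a common input $E_r$ is constant, which they call synchrony, while $E_l$ satisfies a closed equation. They then choose the difference of the inputs so that the error descends a cost function.

We regard $\tilde X$ as an observer of $X$ whose input must remain Brownian. For $d=1$ we use synchrony to store a small error and amplify it. For $d\ge2$ we reverse the cost argument: we construct a cost of the error that tends to $-\infty$ at zero error and has nonnegative drift under every coupling.

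The invariant difference of areas already appears in [1, 3], and the description of couplings by correlation matrices is from [3]. Costs defined implicitly through dilations go back to Korobov [12]. The cross term in Section 3 is the usual hypocoercive device [13]. Induction combined with scaling, used in Section 5, follows the pattern of [2, 5].

## 2. A criterion for never meeting

For a co-adapted coupling, $d[\tilde B^i,B^j]=J_{ij}(t)\,dt$ with $\|J(t)\|_{\rm op}\le1$. The set of such matrices is the convex hull of $O(d)$. Put
$$S_t=\tfrac12(\tilde B_t+B_t),\qquad D_t=\tfrac12(\tilde B_t-B_t).$$
For fixed $J$, let $(S,D)$ be a centred Gaussian vector whose covariance is the covariation rate of $(S_t,D_t)$. Write $\langle\cdot\rangle$ for its expectation. Then
$$\langle SS^{\mathsf T}\rangle+\langle DD^{\mathsf T}\rangle=I,\qquad \langle DS^{\mathsf T}\rangle\ \text{is antisymmetric}.\tag{2}$$

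Our error processes $\xi_t\in\mathbb R^n$ solve Itô equations driven by $(S_t,D_t)$, with drift affine in $J$. For a smooth function $F$, let $\mathcal LF$ be the drift of $F(\xi_t)$. Let $\partial F$ be the linear form in $(S,D)$ that gives its martingale part.

The equations will be homogeneous under dilations $\delta_a$ with positive weights:
$$\mathcal L(F\circ\delta_a)=a^2(\mathcal LF)\circ\delta_a,\qquad \partial(F\circ\delta_a)=a(\partial F)\circ\delta_a.$$
Let $\mathcal EF=\frac{d}{ds}F\circ\delta_{e^s}\big|_{s=0}$. For a smooth function $T$ and a linear form $\lambda$ in $(S,D)$, define
$$\Psi_T(\lambda)=\mathcal LT-\langle\lambda\,\partial\mathcal ET\rangle+\tfrac12(\mathcal E^2T)\langle\lambda^2\rangle.$$
Where $\mathcal E^2T>0$, completing the square gives
$$\Psi_T(\lambda)\ \ge\ \Psi_T^*:=\mathcal LT-\frac{\langle(\partial\mathcal ET)^2\rangle}{2\,\mathcal E^2T}.\tag{3}$$

**Lemma 5.** Let $\Sigma\subset\mathbb R^n\setminus\{0\}$ be a smooth hypersurface that every nonzero dilation orbit crosses exactly once, transversally. Suppose that on $\Sigma$:

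1. $\mathcal ET>0$, and either $T$ or $\mathcal ET$ is constant;
2. $\Psi_T(\lambda)\ge0$ for all $\lambda$ and all $J\in O(d)$.

If $\xi_0\neq0$, then under every co-adapted coupling $\xi$ almost surely never hits $0$.

*Proof.* Since $\Psi_T(\lambda)$ is affine in $J$, condition 2 holds whenever $\|J\|_{\rm op}\le1$.

Define $\sigma(\xi)$ by requiring $\hat\xi:=\delta_{e^{-\sigma}}\xi\in\Sigma$. Then $\sigma$ is smooth, $\Sigma$ is compact, and $\sigma\to-\infty$ as $\xi\to0$. Let $\tau$ be the hitting time of $0$.

On $[0,\tau)$, apply Itô's formula to $(\xi,s)\mapsto T(\delta_{e^{-s}}\xi)$ along $(\xi_t,\sigma(\xi_t))$. It shows that
$$dT(\hat\xi)+\mathcal ET(\hat\xi)\,d\sigma$$
has drift $e^{-2\sigma}\Psi_T(\partial\sigma)\ge0$, with $\Psi_T$ and $\partial\sigma$ evaluated at $\hat\xi$.

If $T$ is constant on $\Sigma$, put $V=\sigma$. If $\mathcal ET=c$ on $\Sigma$, put $V=c\sigma+T(\hat\xi)$. In either case $V$ is a continuous local martingale on $[0,\tau)$ plus a nondecreasing process.

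On $\{\tau<\infty\}$ we have $V\to-\infty$, so the local martingale tends to $-\infty$. A time-changed Brownian motion almost surely does not do this. ∎

Notation introduced in each of the next three sections is local to that section.

## 3. Proof of Theorem 2

### The error and the cost

Put
$$x=D_t,\qquad v=\tfrac3{16}(\tilde A_1-A_1),\qquad k=vS_t-\tfrac3{32}(\tilde A_2-A_2).$$
The two copies agree exactly when $(x,v,k)=0$. Since $\tilde B^2-B^2=4xS_t$,
$$dx=dD_t,\qquad dv=\tfrac38x\,dt,\qquad dk=v\,dS_t.$$
This system is homogeneous with weights $(1,3,4)$.

Choose a smooth convex $\chi$ with $\chi'=0$ on $(-\infty,\frac19]$ and $\chi'=1$ on $[\frac9{80},\infty)$. Define
$$Q=\tfrac25|x|^2+\operatorname{Re}(\bar xv)+|v|^2,\qquad T=\tfrac35|x|^2+2|k|^2+\chi(Q),\qquad \Sigma=\{\mathcal ET=8\}.$$

At a given point put $u=\chi'(Q)\in[0,1]$ and $\alpha=(3+2u)/5\ge u$. Treating these as constants, define
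$$T_u=\alpha|x|^2+u\operatorname{Re}(\bar xv)+u|v|^2+2|k|^2.$$
At that point the chain rule gives $\mathcal ET=\mathcal ET_u$, $\mathcal E^2T\ge\mathcal E^2T_u$, and
$$\Psi_T(\lambda)=\Psi_{T_u}(\lambda)+\tfrac12\chi''(Q)\langle(\partial Q-\lambda\,\mathcal EQ)^2\rangle\ \ge\ \Psi_{T_u}(\lambda).$$
Moreover,
$$\mathcal ET_u=2\alpha|x|^2+4u\operatorname{Re}(\bar xv)+6u|v|^2+16|k|^2,$$
$$m:=\tfrac14\mathcal E^2T_u=\alpha|x|^2+4u\operatorname{Re}(\bar xv)+9u|v|^2+32|k|^2.$$
Both forms are positive definite if $u>0$. If $u=0$, they are nonnegative and vanish at the same points. Hence along each nonzero orbit $\mathcal ET$ increases from $0$ to $\infty$, and crosses the value 8 once, transversally.

By Lemma 5 it remains to prove $\Psi^*:=\Psi^*_{T_u}\ge0$ on $\Sigma$, for every $J\in O(2)$.

### Scalar notation

Set
$$P=|x+v|^2,\qquad U=|v|^2,\qquad \rho=\operatorname{Re}\big(\overline{(x+v)}\,v\big),$$
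so that $\rho^2\le PU$ and $5Q=2P+\rho+2U$. Also set
$$f=\alpha x+uv,\quad F=|f|^2/\alpha,\quad H=32|k|^2,\quad n=m-F-H,\quad \Delta=\tfrac{3u}{16}(P-U).$$
Formula (3) becomes
$$\Psi^*=\alpha\langle|D|^2\rangle+2U\langle|S|^2\rangle+2\Delta-\frac2m\Big\langle\big(\operatorname{Re}(\bar fD)+8\operatorname{Re}(\bar kvS)\big)^2\Big\rangle.\tag{4}$$

We have $n=2u\operatorname{Re}(\bar xv)+(9u-u^2/\alpha)U$. On $\Sigma$ we have $4F+H=16-(12u-4u^2/\alpha)U$. Since $u\le\alpha$, these give
$$n\ge u(2\rho+6U)\ge-uP/6,\qquad 16-12uU\le4F+H\le16-8uU.\tag{5}$$

If $u=1$, then $F=P$, $n=2\rho+6U$ and $H=16-4P-8U\ge0$. If $u<1$, then $Q\le\frac9{80}$, which gives $P,U\le\frac3{10}$ and $|x|^2\le\frac34$. In all cases $P\le4$ and $U\le2$.

### Reflections

If $J$ is a reflection, $D$ and $S$ are independent standard real Gaussians along perpendicular lines. So (4) gives
$$\Psi^*\ge\alpha+2U+2\Delta-\frac2m(\alpha F+2UH).\tag{6}$$

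*Case $u<1$.* By convexity, $F\le(\alpha-u)|x|^2+uP\le\frac9{20}$. By (5), $n\ge-u/20$ and $m\ge10$. Also $\alpha-2U\ge2u/5$. The right side of (6) equals
$$(\alpha-2U)\Big(1-\frac{2F}m\Big)+\frac{4Un}m+2\Delta\ \ge\ u\Big(\frac9{25}-\frac3{500}-\frac9{80}\Big)\ \ge\ 0.$$

*Case $u=1$.* Put $w=\sqrt{PU}$. Then $m\ge16-3P-2U-2w$, so
$$\begin{aligned}8m\Psi^*&\ge(8+3P+13U)(16-3P-2U-2w)-16P-32U(16-4P-8U)\\&=128+8P-320U-9P^2+83PU+230U^2-(16+6P+26U)w.\end{aligned}$$
Use the inequalities
$$16w\le4+16PU,\qquad 6Pw\le\tfrac12P^2+18PU,\qquad 26Uw\le13U^2+13PU.$$
They give
$$8m\Psi^*\ge124+8P-320U-\tfrac{19}2P^2+36PU+217U^2.$$
This is concave in $P\in[0,4-2U]$. Its values at the two endpoints are
$$124-320U+217U^2\qquad\text{and}\qquad4-40U+107U^2.$$
Both have negative discriminant, so both are positive.

### Rotations

If $J$ is a rotation, we can write $S=c\,\omega$ and $D=is\,\omega$. Here $c^2+s^2=1$, and $\omega$ has independent standard Gaussian real and imaginary parts. By (4),
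$$\tfrac12\Psi^*\ge(\alpha+\Delta)s^2+(2U+\Delta)c^2-\frac1m\Big(|s|\sqrt{\alpha F}+|c|\sqrt{2UH}\Big)^2.$$
If $u=0$, then $\Delta=n=0$, and this is nonnegative by Cauchy–Schwarz.

Suppose $u>0$. Then
$$2P+\rho+2U\ge\tfrac59,\tag{7}$$
and both $\alpha+\Delta$ and $2U+\Delta$ are positive. By Cauchy–Schwarz it suffices to prove $\frac{\alpha F}{\alpha+\Delta}+\frac{2UH}{2U+\Delta}\le m$. Equivalently, we need
$$n+\Delta\Omega\ge0,\qquad\text{where }\ \Omega=\frac F{\alpha+\Delta}+\frac H{2U+\Delta}.\tag{8}$$

*Case $P\ge U$.* Here $\Delta\ge0$, so we may assume $n<0$. Then (5) forces $P>9U$, and hence $\Delta\ge uP/6\ge-n$. Also $U\le\frac49$ and $\Delta\le\frac34$, so $\Omega\ge(4F+H)/7>1$ by (5). This proves (8).

*Case $P<U$ and $U\ge1$.* Here $u=1$, $n\ge4U$, $F\le2$ and $H\le8$. The denominators in $\Omega$ are at least $\frac58$ and $\frac{29}{16}$ respectively, so $\Omega<8$. Thus $-\Delta\Omega\le\frac32U<n$.

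*Case $P<U\le1$.* We have $2U-3\Delta\le2+\frac{9u}{16}\le4\alpha$, that is, $2U+\Delta\le4(\alpha+\Delta)$.

From (7) and $\rho\le P+U/4$ we get
$$3(U-P)\le\tfrac{21}4U-\tfrac59\le16U^2,$$
so $\Delta\ge-uU^2$. Together with (5), these bounds give
$$\Omega\le\frac{4F+H}{2U+\Delta}\le\frac{16-8uU}{2U-uU^2}=\frac8U.$$
Therefore (8) follows once we show
$$R:=U(2\rho+6U)-\tfrac32(U-P)\ge0.$$

If $\frac4{15}\le U\le1$, use $2U|\rho|\le\frac32P+\frac23U^3$ to get $R\ge U(6U-\frac32-\frac23U^2)>0$.

If $U\le\frac4{15}$, then (7) gives $\frac32U\le\frac{27}{10}U(2P+\rho+2U)$. Hence
$$R\ge\tfrac35U^2-\tfrac7{10}U\rho+\big(\tfrac32-\tfrac{27}5U\big)P\ge\tfrac35U^2-\tfrac7{10}U\sqrt{PU}+\tfrac3{50}P.$$
This is nonnegative because $\frac{49}{100}U\le\frac{49}{375}<4\cdot\frac35\cdot\frac3{50}$.

All cases are covered, and Theorem 2 follows. ∎

## 4. Proof of Theorem 3

### The group and the error

Let $\mathrm{Sym}_0$ be the space of traceless symmetric $3\times3$ matrices, with the Frobenius norm. For $a,b\in\mathbb R^3$ put
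$$a\odot b=\tfrac12(ab^{\mathsf T}+ba^{\mathsf T})-\tfrac13(a\cdot b)I,\qquad\text{so that}\qquad |a\odot b|^2=\tfrac12|a|^2|b|^2+\tfrac16(a\cdot b)^2.$$

Define a graded Lie algebra $\mathbb R^3\oplus\mathbb R^3\oplus\mathrm{Sym}_0$ as follows. For $a,b$ in the first layer and $y$ in the second, set $[a,b]=a\times b$ and $[y,a]=y\odot a$. The Jacobi identity holds because
$$(a\times b)c^{\mathsf T}+(b\times c)a^{\mathsf T}+(c\times a)b^{\mathsf T}=\det(a,b,c)\,I.$$
Let $G$ be the corresponding Carnot group. Its Brownian motion solves $dX=X\circ dB$, with $B$ in the first layer.

By the Baker–Campbell–Hausdorff formula, $\ell=\log(X^{-1}\tilde X)$ satisfies
$$d\ell=2\,dD_t+[\ell,\circ\,dS_t]+\tfrac16[\ell,[\ell,\circ\,dD_t]].$$
Write $\ell=2(x,y,z)$ and $h=\langle D\times S\rangle$. In Itô form,
$$\begin{aligned}dx&=dD_t,\\ dy&=x\times dS_t+\tfrac12h\,dt,\\ dz&=y\odot dS_t-\tfrac13(x\times dD_t)\odot x-\tfrac23\langle(x\times D)\odot D\rangle\,dt.\end{aligned}\tag{9}$$
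For the last line, the Itô correction is $\frac12\langle(x\times S)\odot S\rangle-\frac16\langle(x\times D)\odot D\rangle$. It takes the stated form by (2) and the identity $\sum_i(x\times e_i)\odot e_i=0$.

The system is homogeneous with weights $(1,2,3)$. We apply Lemma 5 with
$$T=|x|^2+\tfrac12|y|^2+|z|^2,\qquad \Sigma=\{T=1\}.$$

### Reduction to three inequalities

On $\Sigma$ put
$$P=|x|^2,\qquad Y=\tfrac12|y|^2,\qquad Z=|z|^2,\qquad m=P+4Y+9Z,\qquad \kappa=2/m,$$
$$(p,q,r)=(P,4Y,9Z)/m,\qquad \nu=\sqrt{PZ},\qquad \theta=\sqrt{pr}=3\nu/m.$$
Thus $P+Y+Z=p+q+r=1$ and $1\le m\le9-8P$. Define
$$f_1=x\times zx,\qquad f=x+f_1,\qquad g=y\times x+3zy.$$
Then $\mathcal E^2T=4m$ and $\partial\mathcal ET=4(f\cdot D+g\cdot S)$. By (3) and (9),
$$\begin{aligned}\Psi_T^*=\Big\langle&|D|^2+\tfrac12|x\times S|^2+\big|y\odot S-\tfrac13(x\times D)\odot x\big|^2\\&-\tfrac43(x\times D)\cdot zD-\kappa(f\cdot D+g\cdot S)^2\Big\rangle+\tfrac12y\cdot h.\end{aligned}$$

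By (2), $\langle(a\cdot D)(b\cdot S)\rangle=\frac12(a\times b)\cdot h$. The cross term of the third square therefore has expectation $\big(\frac P6y-\frac12(x\cdot y)x\big)\cdot h$. Dropping the nonnegative term $\frac19|(x\times D)\odot x|^2$ gives
$$\Psi_T^*\ge\langle A(S)\rangle+\langle C(D)\rangle+v\cdot h,\tag{10}$$
where
$$\begin{aligned}A(n)&=\tfrac12|x\times n|^2+|y\odot n|^2-\kappa(g\cdot n)^2,\\ C(n)&=|n|^2-\tfrac43(x\times n)\cdot zn-\kappa(f\cdot n)^2,\\ v&=v_0-\kappa f\times g,\qquad v_0=cy-\tfrac12(x\cdot y)x,\qquad c=\tfrac12+\tfrac P6.\end{aligned}$$
The two quadratic forms have traces
$$\operatorname{tr}A=P+\tfrac53|y|^2-\kappa|g|^2,\qquad \operatorname{tr}C=3-\kappa|f|^2.$$
Put $H=C-A$.

Every $J\in O(3)$ has a unit vector $n$ with $Jn=\pm n$ such that $J$ acts on $n^\perp$ as a rotation, say by $2\varphi$. According to the sign, the right side of (10) is one of
$$\cos^2\!\varphi\,\operatorname{tr}A+\sin^2\!\varphi\,(\operatorname{tr}C-H(n))\pm2\sin\varphi\cos\varphi\;v\cdot n,$$
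$$\cos^2\!\varphi\,(\operatorname{tr}A+H(n))+\sin^2\!\varphi\,\operatorname{tr}C\pm2\sin\varphi\cos\varphi\;v\cdot n.$$
Both are nonnegative by the following lemma.

**Lemma 6.** Let $M=\frac32q+r$. For every unit vector $n$:

- (a) $\operatorname{tr}A\ge0$ and $|v|^2\le M\operatorname{tr}A-p^2|y|^2$;
- (b) $\operatorname{tr}C-H(n)\ge M$;
- (c) $\operatorname{tr}C>0$ and $(\operatorname{tr}A+H(n))\operatorname{tr}C\ge|v|^2$.

### Preliminary bounds

For a unit vector $n$, write $zn=\mu n+w$ with $w\perp n$. Since $z$ is symmetric and traceless, $\frac32\mu^2+2|w|^2\le Z$. Hence
$$|w|^2\le Z/2,\qquad |zn|^2\le2Z/3.\tag{11}$$

It follows that $|f_1|^2\le P^2Z/2$. Also $f_1\perp x$, and $PZ=rPm/9\le rP(9-8P)/9\le\frac9{32}r$. Therefore
$$\kappa|f|^2=2p+\kappa|f_1|^2,\qquad \kappa|f_1|^2\le pPZ\le\tfrac9{32}\theta^2.\tag{12}$$

Put $a=y\times x$. Since $a\perp y$, (11) gives
$$6\kappa|a\cdot zy|\le2\sqrt2\,\theta|y|^2,\qquad 9\kappa|zy|^2\le\tfrac43r|y|^2.\tag{13}$$
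Consequently
$$\kappa|g|^2\le\big(2p+2\sqrt2\,\theta+\tfrac43r\big)|y|^2\le\tfrac{25}8|y|^2.\tag{14}$$
The last step uses $(\frac{25}8-2)(\frac{25}8-\frac43)>2$. By (12) and (14), $\kappa|f_1||g|\le\frac{15}{16}\theta|y|$.

### Proof of (a)

If $y=0$, then $g=v=0$ and the claim is immediate. Assume $y\ne0$, so that $q,M>0$. Put $L=M+2p\ge1>c$.

We have $|v_0|\le c|y|$ and $v_0\cdot(x\times g)=c\,a\cdot g$. Expanding $|v|^2$ gives
$$|v|^2+M\kappa|g|^2\le|v_0|^2+\kappa\big(L|g|^2-2c\,a\cdot g\big)+\big(\tfrac{15}8c\theta+\theta^2\big)|y|^2.$$
Here
$$L|g|^2-2c\,a\cdot g=(L-2c)|a|^2+6(L-c)\,a\cdot zy+9L|zy|^2.$$

Write $|a|^2=\beta P|y|^2$ with $\beta\in[0,1]$. Then $|v_0|^2\le\big(\beta c^2+\frac{1-\beta}4\big)|y|^2$. Using (13), $\frac{15}8\le\frac{4\sqrt2}3$ and $c\ge\frac12$, we obtain
$$\frac{|v|^2+M\kappa|g|^2}{|y|^2}\le\max\big\{\tfrac14,\ c^2+2p(L-2c)\big\}+\tfrac43rL+pr+2\sqrt2\big(L-\tfrac16\big)\theta.\tag{15}$$

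We bound the first and last terms on the right.

Since $p\ge P/(9-8P)$ and $56P^2-75P+27>0$, we have $7P\le3+12p$. Thus $c^2\le\frac14+\frac7{36}P\le\frac{1+p}3$. Also $c\ge\frac12+\frac p6$. So the maximum in (15) is at most
$$\Xi=\tfrac13-\tfrac53p+\tfrac{10}3p^2+2pM.$$
Here $\Xi\ge\frac14$ because $M\ge1-p$.

Next, $L-\frac16=\frac{11}6p+\frac43q+\frac56r$. By AM–GM and convexity of the square,
$$2\sqrt2\big(L-\tfrac16\big)\theta\le\frac{2pr}q+q\big(L-\tfrac16\big)^2\le\frac{2pr}q+q\big(\tfrac72p+2q+r\big).$$

On the other hand, $P/|y|^2=2p/q$, so
$$\frac{M(P+\frac53|y|^2)}{|y|^2}=\tfrac53M+3p+\frac{2pr}q.\tag{16}$$
Finally, expanding with $p+q+r=1$ gives the identity
$$\tfrac53M+3p-\Xi-\tfrac43rL-pr=p^2+q\big(\tfrac72p+\tfrac{13}6q+\tfrac32r\big).$$
Hence (16) exceeds the right side of (15) by at least $p^2$. This is the inequality in (a), and it implies $\operatorname{tr}A\ge0$.

### Proof of (b)

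Put $b=x\times n$ and $\gamma=b\cdot zn$. By (11), $|\gamma|\le|b|\sqrt{Z/2}$.

Since $g\cdot n=y\cdot(b+3zn)$ and $\kappa|y|^2=q$, we have $\kappa(g\cdot n)^2\le q(|b|^2+6\gamma+6Z)$. With (12) and $|y\odot n|^2\ge Y$, this gives
$$\operatorname{tr}C-H(n)\ge2-2p-pPZ+Y-\tfrac12qP-6qZ+R,$$
where
$$R=(1-q)\big(\tfrac12|b|^2+\tfrac43\gamma\big)-\tfrac{14}3q\gamma.$$
Multiply by $m$, and use $P+Y+Z=1$ and $P^2Z\le PZ$:
$$m(\operatorname{tr}C-H(n)-M)\ge PY+8PZ+6Y^2-4YZ+9Z^2+mR.$$

If $\gamma\ge0$, then $mR\ge-\frac{28\sqrt2}3Y\nu\ge-8PZ-\frac{49}9Y^2$. What remains is at least $\frac59Y^2-4YZ+9Z^2\ge0$.

If $\gamma<0$, completing the square in $|b|$ gives $R\ge-\frac49Z$. What remains is at least $6Y^2-\frac{52}9YZ+5Z^2\ge0$.

### Proof of (c)

Put $\Lambda=P+12Y+24Z$. By (12), $\operatorname{tr}C\ge3-2p-r/3=\Lambda/m>0$. By (a),
$$m|v|^2\le(6Y+9Z)\operatorname{tr}A-2P^2Y/m.$$
It therefore suffices to prove
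$$(P+6Y+15Z)\,m\operatorname{tr}A+\Lambda\,mH(n)+2P^2Y\ge0,\tag{17}$$
since (17) then gives $\operatorname{tr}A+H(n)\ge m|v|^2/\Lambda$.

The first inequality in (14) gives
$$m\operatorname{tr}A\ge P^2+\tfrac{10}3PY+9PZ+\tfrac{40}3Y^2+6YZ-12\sqrt2\,Y\nu.\tag{18}$$

To bound $H(n)$, put $\omega=|x\times n|\le\sqrt P$. By (11), $|f_1\cdot n|\le\omega\sqrt{PZ/2}$. Hence
$$(f\cdot n)^2\le P-\omega^2+2P\omega\sqrt{Z/2}+\tfrac12PZ\omega^2.$$
Also $|y\odot n|^2\le\frac43Y$. Dropping the term $\kappa(g\cdot n)^2\ge0$ from $H(n)$, we get
$$mH(n)\ge m\big(1-\tfrac43Y\big)-2P+\omega^2\big(\tfrac32P-\tfrac52Z-PZ\big)-\omega\sqrt{Z/2}\,\big(\tfrac{16}3P+\tfrac{16}3Y+12Z\big).$$
Here
$$m\big(1-\tfrac43Y\big)-2P=-P^2+\tfrac53PY+8PZ-\tfrac43Y^2+YZ+9Z^2.$$
Use the three bounds
$$\omega^2\big(\tfrac52Z+PZ\big)\le\tfrac72PZ,\qquad \tfrac{16}3P\omega\sqrt{Z/2}\le\tfrac32P\omega^2+\tfrac{64}{27}PZ,\qquad 12Z\omega\sqrt{Z/2}\le9Z^2+2PZ.$$
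Since $\frac72+\frac{64}{27}+2<8$, they yield
$$mH(n)\ge-P^2+\tfrac53PY-\tfrac43Y^2+YZ-\tfrac{8\sqrt2}3Y\nu.\tag{19}$$

Insert (18) and (19) into (17). Its left side is at least
$$\begin{aligned}&P^2Y+52PY^2+151PYZ+135PZ^2+64Y^3+216Y^2Z+114YZ^2\\&\qquad-\sqrt2\,Y\nu\big(\tfrac{44}3P+104Y+244Z\big).\end{aligned}$$
The subtracted term is at most $Y\nu(21P+148Y+346Z)$. It is covered by the four AM–GM inequalities
$$21PY\nu\le P^2Y+111PYZ,\qquad 148Y^2\nu\le52PY^2+106Y^2Z,$$
$$135YZ\nu\le40PYZ+114YZ^2,\qquad 211YZ\nu\le135PZ^2+110Y^2Z.$$
This proves (17), and with it Lemma 6. ∎

### Conclusion

We have shown that $\Psi_T^*\ge0$ on $\Sigma$ for all $J\in O(3)$. By Lemma 5, co-adapted Brownian motions on $G$ started at distinct points almost surely never meet.

For $d,N\ge3$, the free Carnot group of rank $d$ and step $N$ maps homomorphically onto $G$. Send the first three generators to the standard basis of the first layer, and the others to zero. A co-adapted coupling projects to a co-adapted coupling. So Brownian motions whose starting points have distinct images never meet.

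For $N\le2$, Kendall [3] constructs successful co-adapted couplings of $d$-dimensional Brownian motion with all its Lévy areas. This proves Theorem 3. ∎

**Proof of Corollary 4.** The structure constants of $G$ are rational, so by Malcev's criterion $G$ has a cocompact lattice $\Gamma$. Project Brownian motion to $\Gamma\backslash G$. Its generator is a bracket-generating sum of squares on a compact connected manifold. Its heat kernel is therefore smooth and strictly positive, and Doeblin's condition gives uniform exponential convergence.

A co-adapted coupling from distinct points lifts, using the same driving Brownian motions, to a co-adapted pair $(X,\tilde X)$ on $G$. The projections meet only if $\gamma X_t=\tilde X_t$ for some $t$ and some $\gamma\in\Gamma$. For each $\gamma$, this has probability zero by Theorem 3. Since $\Gamma$ is countable, the corollary follows. ∎

## 5. Proof of Theorem 1

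Write $G_n=G_{1,n}$. Let $\mathfrak i$ be the ideal generated by $e_1$, and let $\mathfrak i_j$ be its part of weight $j$. Compatibility means that $X_0^{-1}\tilde X_0\in\exp\mathfrak i$. For $n\ge3$, the space $\mathfrak i_n$ is central in the Lie algebra of $G_n$, and
$$\mathfrak i_n=[\mathfrak i_{n-2},e_0]+[\mathfrak i_{n-1},e_1].\tag{20}$$
Put $\|\exp\ell\|=\max_j|\ell_j|^{1/j}$, where $\ell_j$ is the part of $\ell$ of weight $j$. Then $\|g^{-1}\|=\|g\|$ and $\|gg'\|\le C(\|g\|+\|g'\|)$.

Write $\zeta\prec a$ if $\mathbb E|\zeta|^q\le Ca^q$ for some $q,C>0$ that do not depend on the starting error or on the parameter $\varepsilon$ below. This relation respects finite sums, products and positive powers. Bounds for steps begun at stopping times are understood conditionally.

If $\tau\prec a^2$ and $X$ solves (1), then
$$\sup_{t\le\tau}\|X_0^{-1}X_t\|\prec a.\tag{21}$$
Indeed, by scaling, the probability that the supremum exceeds $Ra$ is at most
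$$\mathbb P(\tau>Ra^2)+\mathbb P\Big(\sup_{t\le1}\|X_0^{-1}X_t\|>\sqrt R\Big),$$
and both terms decay at least polynomially in $R$.

We prove the following statement by induction.

**$(H_n)$** For each $g\in\exp\mathfrak i\subset G_n$ there is a co-adapted coupling with $X_0^{-1}\tilde X_0=g$, measurable in $g$, whose meeting time satisfies $\tau\prec\|g\|^2$.

For $n\le2$, reflection coupling proves this, because $\mathfrak i_2=0$. Let $n\ge3$ and assume $(H_{n-1})$. Every coupling below is a concatenation of reflection and synchronous phases.

**Basic step.** Given the error $X^{-1}\tilde X=g$, apply $(H_{n-1})$ to its image in $G_{n-1}$. This takes time $\prec\|g\|^2$. It leaves a central error $\exp\eta$ with $\eta\in\mathfrak i_n$. Applying (21) to both copies gives $|\eta|\prec\|g\|^n$.

**A loop.** Suppose the error is $\exp c$ with $c\in\mathfrak i_n$. Restart the clock and translate so that $X_0$ is the identity. Let $w$ lie in $\mathfrak i_{n-2}$ or $\mathfrak i_{n-1}$, and let $0<\varepsilon\le1$.

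1. Apply the basic step to the pair $\big(\exp(\varepsilon w)X,\ \exp(-c)\tilde X\big)$. At its final time $\tau_1$,
$$\tilde XX^{-1}=\exp(c+\eta_1)\exp(\varepsilon w).$$
2. Couple synchronously until a stopping time $\tau_2\ge\tau_1$. By synchrony, $\tilde XX^{-1}$ does not change. So at time $\tau_2$,
$$X^{-1}\tilde X=\exp(c+\eta_1)\exp(\varepsilon\operatorname{Ad}_{X^{-1}}w).$$
Write $\varepsilon\operatorname{Ad}_{X^{-1}}w=\ell+b$, where $b\in\mathfrak i_n$ and $\ell$ has only weights below $n$.
3. Apply the basic step to the pair $\big(X,\ \exp(-c-\eta_1-b)\tilde X\big)$, whose error is $\exp\ell$. Call its residual $\eta_2$.

The loop replaces the central error $c$ by $c+b+\eta_1+\eta_2$.

**A contracting round.** Suppose $|c|=1$. Using (20) and a fixed linear right inverse, write
$$-c=[w_0,e_0]+[w_1,e_1],$$
with $w_0\in\mathfrak i_{n-2}$ and $w_1\in\mathfrak i_{n-1}$ bounded.

First perform a loop with $w=w_0$ and $\tau_2=\max(\tau_1,1/\varepsilon)$. Then $|\varepsilon\tau_2-1|\le\varepsilon\tau_1\prec\varepsilon$, and $\beta:=B_{\tau_2}\prec\varepsilon^{-1/2}$. Since $\log X_t=B_te_1+te_0$ modulo terms of weight at least 3,
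$$\ell=\varepsilon w_0+\varepsilon\beta[w_0,e_1],\qquad b=\varepsilon\tau_2[w_0,e_0]+\tfrac12\varepsilon\beta^2[[w_0,e_1],e_1].$$
Thus $|\ell|\prec\varepsilon^{1/2}$, and both residuals are $\prec\varepsilon^{1/2}$.

Next perform a loop with
$$w=w_1-\tfrac12\varepsilon\beta^2[w_0,e_1]\in\mathfrak i_{n-1},\qquad |w|\prec1.$$
For this loop, let $\tau_2$ be the first time after $\tau_1$ at which the restarted $B$ equals $1/\varepsilon$. Then $\tau_2\prec\varepsilon^{-2}$, $\ell=\varepsilon w$ and $b=[w,e_1]$. Both residuals are $\prec\varepsilon$.

After the two loops, the central error $c'$ is the sum of the four residuals and $(\varepsilon\tau_2-1)[w_0,e_0]$ from the first loop. Hence $|c'|\prec\varepsilon^{1/2}$, uniformly over $|c|=1$.

Fix $q>0$ and then $\varepsilon$ so that $\mathbb E|c'|^q\le\frac12$. By Brownian scaling we obtain, for every $c\in\mathfrak i_n$, a round of duration $\prec|c|^{2/n}$ such that
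$$\mathbb E|c'|^q\le\tfrac12|c|^q.$$

**Iteration.** Start with one basic step, which leaves a central error $c_0$ with $|c_0|\prec\|g\|^n$. Then repeat the round. Conditionally on $c_0$, the successive errors satisfy $\mathbb E|c_k|^q\le2^{-k}|c_0|^q$, so $c_k\to0$ almost surely.

Let $\tau'$ be the total duration of the rounds. For sufficiently small $p\in(0,1]$, subadditivity and Jensen's inequality give
$$\mathbb E\big[(\tau')^p\mid c_0\big]\le C\sum_k\mathbb E\big[|c_k|^{2p/n}\mid c_0\big]\le C'|c_0|^{2p/n}.$$
The rounds therefore end at a finite stopping time $\tau\prec\|g\|^2$. By continuity, $X_\tau=\tilde X_\tau$. Couple synchronously from then on. This proves $(H_n)$, and hence Theorem 1. ∎
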